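\documentclass{amsart}

\usepackage[hidelinks]{hyperref}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{ex}[defi]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cC}{\mathscr C}
\newcommand{\cF}{\mathscr F}
\newcommand{\cH}{\mathscr H}
\newcommand{\cK}{\mathscr K}
\newcommand{\cL}{\mathscr L}
\newcommand{\bM}{\operatorname{\mathbf M}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\defl}{\mathrel{\mathop:}=}
\newcommand{\B}{\mathbf B}
\newcommand{\oB}{\mathbf U}
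\newcommand{\curr}[1]{[\![{#1}]\!]}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Uniqueness of spherical Plateau solutions]{Uniqueness and stability of spherical Plateau solutions of locally symmetric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed oriented hyperbolic manifold of dimension at least three has exactly one spherical Plateau solution, which answers a question of Song. The solution is explicit, almost minimizing cycles approach it at a H\"older rate, and the same holds for closed quotients of products of rank one symmetric spaces without two-dimensional factors.
\end{abstract}

\maketitle

\section{Introduction}

This note deals with the following question: Suppose that the infimum of mass in a homology class of an infinite dimensional manifold is not attained. Do the cycles of almost least mass nevertheless single out one metric space?

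The instance we have in mind goes back to Besson, Courtois and Gallot \cite{BCG1} and was formulated for metric currents by Song \cite{S1}. Let $M$ be a closed, oriented, aspherical $m$-manifold with fundamental group $\Gamma$. The group acts by left translations on the unit sphere $S^\infty$ of the real Hilbert space $\ell^2(\Gamma)$. The quotient $Q \defl S^\infty/\Gamma$ is homotopy equivalent to $M$ and carries the distance $d_Q$ induced by the round metric. Let $\cC(M)$ be the set of integral $m$-cycles with compact support in $Q$ that represent the fundamental class of $M$. The infimum of mass on $\cC(M)$ is the \textbf{spherical volume} of $M$. A \textbf{spherical Plateau solution} of $M$ is an intrinsic flat limit of a mass minimizing sequence in $\cC(M)$.

For hyperbolic manifolds the following is known, see \cite{S2}, and \cite{S1} for the other locally symmetric spaces of rank one.

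\begin{prop}
	\label{prop:song}
	Suppose $(M,g_0)$ is a closed, oriented hyperbolic manifold of dimension $m \geq 3$. Then every spherical Plateau solution of $M$, equipped with its induced length distance, is isomorphic to $(M,\frac{(m-1)^2}{4m}g_0)$.
\end{prop}

This does not determine the solutions themselves. Indeed, $Q$ has diameter at most $\pi/2$, so the distance of a solution is in general far from its length distance. Song asks in \cite{S1} whether the solution is unique, see also \cite{S2}. Our main result gives a positive answer in a quantitative form and for a larger class of manifolds.

\begin{thm}
	\label{thm:main}
	Suppose $X = X_1 \times \dots \times X_k$ is a product of rank one symmetric spaces of noncompact type such that:
	\begin{enumerate}[$\qquad$(1)]
		\item $X_i$ has dimension $m_i \geq 3$,
		\item $X$ carries the metric $g = \bigoplus_i \frac{h_i^2}{4m_i}g_i$, where $g_i$ is the symmetric metric on $X_i$ with maximal sectional curvature $-1$ and $h_i$ is its volume entropy.
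	\end{enumerate}
	Let $M = \Gamma\backslash X$ be a closed, oriented manifold, let $\Xi$ be the Harish-Chandra kernel of $X$ and set
	\[
	d_\Xi(\Gamma x,\Gamma y) \defl \inf_{\gamma \in \Gamma} \arccos \Xi(x,\gamma y) \ .
	\]
	Then the spherical volume of $M$ is $\Vol(M,g)$, and there are $c,\kappa > 0$, depending only on $M$, with the following property. If $0 < \delta \leq 1$ and $C \in \cC(M)$ satisfies $\bM(C) \leq \Vol(M,g) + \delta$, then
	\[
	d_{\cF}\bigl(C,(M,d_\Xi,\curr M)\bigr) \leq c\,\delta^\kappa \ .
	\]
	In particular, every minimizing sequence converges, and $(M,d_\Xi,\curr M)$ is the only spherical Plateau solution of $M$.
\end{thm}

For example, if $M$ is a hyperbolic $3$-manifold and two points have hyperbolic distance $r$ in $M$, then their distance in the spherical Plateau solution is
\[
\arccos \frac{r}{\sinh r} \ .
\]
The length distance induced by $d_\Xi$ is that of $g$, so the theorem contains Proposition~\ref{prop:song}. For $k \geq 2$ the lattice $\Gamma$ may be irreducible, and to our knowledge even the analogue of Proposition~\ref{prop:song} was not known in this case. The value of the spherical volume is included for completeness. It comes from the barycenter estimates of \cite{BCG2}, and of \cite{CF,BCG3} for products. In dimension two, where uniqueness fails, Caniato, Li and Song \cite{CLS} classified the related equivariant area minimizing maps into Hilbert spheres.

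A few words on the terminology. Currents are those of Ambrosio and Kirchheim \cite{AK}, and $d_{\cF}$ is the intrinsic flat distance of Sormani and Wenger \cite{SW}, see Subsection~\ref{sec:currents}. The kernel $\Xi(x,y)$ is the inner product of the square roots of the visual measures of $x$ and $y$, see \eqref{eq:xi}. A cycle $C$ represents the fundamental class if $F_\# C = \curr M$ for a locally Lipschitz map $F : Q \to M$ which lifts to an equivariant map $S^\infty \to X$. Any two such maps are joined by a geodesic homotopy, so the choice of $F$ is irrelevant.

The proof is based on the method by which Z\"ust \cite{Z} obtains Lipschitz-volume rigidity among integral currents; see \cite{BCS,DNP} for earlier results of that kind. There, equality of volumes forces almost every zero-dimensional slice to be a single point. The slices are $\BV$-functions of the base point, as in \cite{JS} and \cite[Section~7]{AK}, and a bound on a maximal function then makes the inverse map Lipschitz. We run this argument for the barycenter map $\beta : Q \to M$, which does not increase $m$-volume but need not be $1$-Lipschitz. The new point is the choice of test functions. Where the Jacobian of $\beta$ is close to $1$, the tangent planes of $C$ are close to those of an explicit family of leaves in $\ell^2(\Gamma)$. We test the slices with a map that is constant on these leaves. The resulting $\BV$-functions have small variation, and so most of $C$ follows a single leaf over a large ball of $X$. This is Proposition~\ref{prop:leaf}. A leaf that stays close to the unit sphere must come from an almost uniform measure at infinity, and this determines all inner products between points of the lifted cycle, see Proposition~\ref{prop:kernel}. A homotopy then yields the bound on the flat distance.

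Assumption (1) cannot be dropped, and intrinsic flat convergence cannot be improved to Gromov-Hausdorff convergence of the supports. Both points are discussed in Section~\ref{sec:comments}.

\section{Preliminaries}

Throughout, $X$, $\Gamma$ and $M$ are as in Theorem~\ref{thm:main}, $m \defl \sum_i m_i$ and $V \defl \Vol(M,g)$. The distance of $(X,g)$ is $d$, and $o \in X$ is a base point. Closed and open balls are written $\B(x,r)$ and $\oB(x,r)$. The letters $c$ and $\kappa$ denote positive constants that depend only on $M$ and may change from line to line.

\subsection{Currents and slices}
\label{sec:currents}

Let $T$ be an integral $m$-current in $S^\infty$, or in a space locally isometric to it. By \cite[Section~9]{AK} there are an oriented, countably $\cH^m$-rectifiable Borel set $S \subset \spt(T)$ and a multiplicity $\theta : S \to \{1,2,\dots\}$ such that $\|T\| = \theta\,\cH^m\res S$ and
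\begin{equation}
	\label{eq:rep}
	T(\varphi,\pi_1,\dots,\pi_m) = \int \varphi \det(d^S\pi)\,d\|T\| \ .
\end{equation}
Here $d^S$ is the tangential differential. It vanishes almost everywhere on each level set of a Lipschitz function. Let $F$ be a smooth map into an oriented Riemannian $m$-manifold, and let $J$ be its Jacobian along $S$. The area formula of \cite{AK2} reads
\begin{equation}
	\label{eq:area}
	\int_B J\,d\|T\| = \int \sum_{f \in B \cap S \cap F^{-1}(y)} \theta(f)\,d\cH^m(y)
\end{equation}
for Borel sets $B$. For almost every $y$ the slice $\langle T,F,y\rangle$ is the finite sum of the currents $\pm\theta(f)\curr f$ over $f \in S \cap F^{-1}(y)$, with signs given by the orientations. The sum of its coefficients is the multiplicity of $F_\# T$ at $y$. All of this is local and applies to the locally integral currents of \cite{L} as well.

The next lemma is the estimate behind \cite[Proposition~3.1]{Z}, with Lipschitz constants replaced by tangential derivatives.

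\begin{lem}
	\label{lem:bv}
	Suppose $T$ is a locally integral $m$-cycle in $S^\infty$, $\pi : S^\infty \to \R^m$ is smooth and proper on $\spt(T)$, and $\varphi : S^\infty \to \R$ is locally Lipschitz. Then $u(y) \defl \langle T,\pi,y\rangle(\varphi)$ belongs to $\BV_{\rm loc}(\R^m)$ and
	\[
	|Du| \leq m\,\pi_\#\bigl(|d^S\varphi|\,|d^S\pi|^{m-1}\,\|T\|\bigr) \ .
	\]
\end{lem}

\begin{proof}
Let $\psi \in C_c^\infty(\R^m)$ and let $\hat\pi_j$ be $\pi$ with the $j$th component omitted. The area formula, the chain rule and $\partial T = 0$ give
\[
\int u\,\partial_j\psi\,d\cL^m = T\bigl(\varphi\cdot(\partial_j\psi)\circ\pi,\pi\bigr) = \pm T(\varphi,\psi\circ\pi,\hat\pi_j) = \mp T(\psi\circ\pi,\varphi,\hat\pi_j) \ .
\]
Now estimate the last term by \eqref{eq:rep} and sum over $j$.
\end{proof}

Let $\mu$ be a finite measure on $\R^m$ with Hardy-Littlewood maximal function $M_\mu$. Then $\cL^m(\{M_\mu > \lambda\}) \leq c\mu(\R^m)/\lambda$. If $u \in \BV_{\rm loc}(\R^m)$ satisfies $|Du| \leq \mu$ on $\oB(0,6r)$, then
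\begin{equation}
	\label{eq:maximal}
	|u(y) - u(y')| \leq c\,\bigl(M_\mu(y) + M_\mu(y')\bigr)|y-y'|
\end{equation}
for all Lebesgue points $y,y' \in \B(0,r)$ of $u$. See \cite[Lemma~7.1]{L} or \cite[Lemma~7.3]{AK}; only balls of radius at most $2|y-y'|$ around $y$ and $y'$ enter this estimate.

The intrinsic flat distance $d_{\cF}$ of two integral currents is the infimum of $\bM(W') + \bM(W)$ over all isometric embeddings of their supports into a common complete metric space and all ways to write their difference as $W' + \partial W$ with integral currents $W'$ and $W$. It vanishes exactly if the currents differ by an isometry of their supports, see \cite{SW,W2}.

We also need the standard estimate for affine homotopies, which follows from the product construction in \cite[Section~10]{AK} and \cite{W1}. Let $T$ be an integral $m$-current with compact support. Let $F_0$ and $F_1$ be $c$-Lipschitz maps from $\spt(T)$ into a Banach space with $\|F_0 - F_1\| \leq \eta$. Then there are integral currents $W'$ and $W$ with
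\begin{equation}
	\label{eq:homotopy}
	F_{1\#}T - F_{0\#}T = W' + \partial W \ , \quad \bM(W') + \bM(W) \leq c\eta\bigl(\bM(\partial T) + \bM(T)\bigr) \ .
\end{equation}

\subsection{A determinant inequality}

The factor $X_i$ is a hyperbolic space over a division algebra of real dimension $q_i \in \{1,2,4,8\}$. It holds $h_i = m_i + q_i - 2$, and $m_i \geq 2q_i$ in case $q_i \geq 2$.

Consider one factor with its metric $g_i$ and drop the index. For a unit vector $v$, the Jacobi operator $-R(\cdot,v)v$ has the eigenvalue $0$ on $v$, the eigenvalue $4$ on a subspace of dimension $q-1$, and the eigenvalue $1$ on the remaining directions. If $\Pi_v$ is the orthogonal projection onto that subspace, then
\[
3\Pi_v = -R(\cdot,v)v - |v|^2 I + v \otimes v \ .
\]
The right-hand side is quadratic in $v$. So there is a parallel linear map $\Lambda$ on symmetric endomorphisms with $\Lambda(v\otimes v) = \Pi_v$ for all unit vectors $v$. It preserves positive semidefiniteness and multiplies traces by $q-1$. Because the isotropy representation is irreducible, $\Lambda(I) = (q-1)I$.

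Let $r$ be the distance to a point $p$ and set $\rho_p \defl \log\cosh r$. This function is smooth and $|\nabla\rho_p| = \tanh r$. The spheres around $p$ have principal curvatures $\coth r$ and $2\coth 2r$, and hence
\begin{equation}
	\label{eq:hessian}
	\nabla^2\rho_p = I - \nabla\rho_p\otimes\nabla\rho_p + \Lambda(\nabla\rho_p\otimes\nabla\rho_p) \ .
\end{equation}
In particular $\rho_p$ is strictly convex, and each of its covariant derivatives of positive order is bounded uniformly in $p$.

We return to the product $(X,g)$ and define, for $p,x \in X$,
\[
w_p(x) \defl \sum_i \frac{h_i}{2}\,\rho_{p_i}(x_i) \ .
\]
This expression is invariant under the isometries of $X$, convex in $x$, and $|\nabla w_p|^2 \leq m$ with respect to $g$. Given a probability measure $\nu$ on $X$ and a point $x$, we consider the $g$-symmetric endomorphisms
\begin{equation}
	\label{eq:hk}
	H \defl \int \nabla w_p\otimes\nabla w_p\,d\nu(p) \ , \qquad K \defl \frac12\int\nabla^2 w_p\,d\nu(p)
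\end{equation}
of $T_xX$. Note that $\tr H \leq m$ and that $K$ is positive definite.

The following lemma is a form of the inequality in \cite[Appendix~B]{BCG2}. The Cayley plane was settled by Ruan \cite{R}, and products are treated in \cite{CF,BCG3}. We give a proof since we need it for measures inside $X$ and with a remainder.

\begin{lem}
	\label{lem:det}
	It holds $\sqrt{\det H} \leq \det K$. If $\sqrt{\det H} \geq (1-\eta)\det K$ for some $\eta \geq 0$, then $|H - I| + |K - I| \leq c\eta^{1/4}$.
\end{lem}

\begin{proof}
Assume first that there is only one factor. Let $P \defl \int\nabla\rho_p\otimes\nabla\rho_p\,d\nu(p)$, computed in the metric of maximal curvature $-1$. Then $\tr P < 1$, and by \eqref{eq:hessian},
\begin{equation}
	\label{eq:blocks}
	H = mP \ , \qquad K = \frac mh\bigl(I - P + \Lambda(P)\bigr) \ .
\end{equation}
Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $P$ and set $s \defl (\det H)^{1/m} \in [0,1]$. We claim that
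\begin{equation}
	\label{eq:detclaim}
	\det(I-P) \geq \bigl(1 - \tfrac1m\bigr)^m s^{m/(m-1)} \ , \quad\text{and}\quad \det(I-P) \geq \tfrac13 s^{3/2} - \tfrac1{27}s^3 \ \text{ if } m = 3 \ .
\end{equation}
Both lower bounds increase with $s$, so we may enlarge $\lambda_1$ until $\sum_j\lambda_j = 1$. Let $e_l$ be the elementary symmetric polynomials in the $\lambda_j$. If $m = 3$, then $\det(I-P) = e_2 - e_3$, $e_3 = s^3/27$ and $e_2^2 \geq 3e_3$. This gives the second bound.

For the first one, consider on the standard simplex the function
\[
\prod_j(1-\lambda_j) - 2\bigl(1-\tfrac1m\bigr)^{m-1}e_2 \ ,
\]
and choose a minimum point with as few nonzero coordinates as possible. If two coordinates vary with fixed sum, the function is affine in their product. Hence the nonzero coordinates of this point are all equal, say to $1/l$. The minimum is thus
\[
\bigl(1-\tfrac1l\bigr)^l - \bigl(1-\tfrac1l\bigr)\bigl(1-\tfrac1m\bigr)^{m-1} \geq 0 \ ,
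\]
because $(1-1/l)^{l-1}$ decreases in $l$. Newton's inequalities for the numbers $m\lambda_j$, whose mean is $1$, give $\frac{2m}{m-1}e_2 \geq s^{m/(m-1)}$. This proves \eqref{eq:detclaim}.

Suppose $q \geq 2$, and let $(v_j)$ and $(v_l')$ be orthonormal eigenbases of $P$ and $\Lambda(P)$. The numbers $\langle\Pi_{v_j}v_l',v_l'\rangle/(q-1)$ form a doubly stochastic matrix, which maps the eigenvalues of $P$ to those of $\Lambda(P)/(q-1)$. By concavity of the logarithm, $\det\Lambda(P) \geq (q-1)^m\det P$. For $q = 1$ this is trivial.

Set $t \defl (\sqrt{\det H}/\det K)^{1/m}$ and assume $s > 0$, as otherwise $t = 0$. Minkowski's determinant inequality and the inequality of arithmetic and geometric means give
\[
t \leq \frac{h\,s^{1/2}}{(m-1)s^{1/(m-1)} + (q-1)s} \leq s^{1/2 - q/h} \ .
\]
The last exponent is positive unless $(m,q)$ is $(4,2)$ or $(3,1)$. In the first of these cases, with $y = s^{1/6}$, the middle term is $4y/(3+y^4) \leq 1 - (1-y)^2$. In the second case, \eqref{eq:detclaim} yields $t^3 \leq 8/(9 - s^{3/2})$. So in all cases
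\begin{equation}
	\label{eq:onefactor}
	t \leq 1 - (1-s)^2/c \ .
\end{equation}

In general $K$ is block diagonal, and the diagonal blocks $H_i$ and $K_i$ are given by \eqref{eq:blocks}. By Fischer's inequality and \eqref{eq:onefactor},
\[
\det H \leq \prod_i\det H_i \leq \prod_i(\det K_i)^2 = (\det K)^2 \ .
\]
For the second statement we may assume that $\eta$ is small, since $H$ and $K$ are bounded. The hypothesis and \eqref{eq:onefactor} imply $\det H_i \geq 1 - c\sqrt\eta$ for all $i$. Therefore $\det H \geq (1-\eta)^2\prod_i\det H_i \geq 1 - c\sqrt\eta$. Because $\tr H \leq m$, the eigenvalues $\lambda$ of $H$ satisfy $\sum(\lambda - 1 - \log\lambda) \leq c\sqrt\eta$, and so $|H - I| \leq c\eta^{1/4}$. Finally, $K$ is an affine function of $H$ which equals $I$ at $H = I$.
\end{proof}

\subsection{The Poisson kernel}
\label{sec:poisson}

Fix $x \in X$. Let $D$ be the product of the closed unit balls of the spaces $(T_{x_i}X_i,g_i)$. Let $\Sigma \subset D$ be the product of the unit spheres, with its uniform probability measure $d\xi$. We identify $X$ with the interior of $D$ by means of $p \mapsto (-\nabla\rho_{p_i}(x_i))_i$. For $z \in X$ set
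\[
b_z(p) \defl w_p(z) - w_p(x) \ .
\]
Along a geodesic of $X_i$, written in a parallel frame, \eqref{eq:hessian} is a polynomial differential equation for $\nabla\rho_{p_i}$ whose solutions stay in the unit ball. By Gronwall's lemma, $b_z$ extends to $D$ with
\begin{equation}
	\label{eq:blip}
	\Lip(b_z) \leq ce^{c\,d(x,z)} \ , \qquad |b_z - b_{z'}| \leq \sqrt m\,d(z,z') \ , \qquad b_x = 0 \ .
\end{equation}
For $\xi \in \Sigma$, the function $z \mapsto b_z(\xi)$ is the sum of the Busemann functions of the directions $\xi_i$ with weights $h_i/2$. So $e^{-2b_z}$ is the product of the Poisson kernels of the factors. It is the density of the visual measure of $z$ with respect to that of $x$, see e.g.\ \cite{BCG2}. The \textbf{Harish-Chandra kernel} is
\begin{equation}
	\label{eq:xi}
	\Xi(y,z) \defl \int_\Sigma e^{-b_y}e^{-b_z}\,d\xi \ .
\end{equation}
It does not depend on $x$ and is invariant under isometries.

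\begin{lem}
	\label{lem:poisson}
	It holds $\Xi(x,z) \leq ce^{-d(x,z)/c}$. Suppose further that $R > 0$ and that $\nu$ is a probability measure on $D$ such that:
	\begin{enumerate}
		\item $\int(1 - |\xi_i|)\,d\nu(\xi) \leq \eta$ for all $i$,
		\item $\bigl|\int e^{-2b_z}\,d\nu - 1\bigr| \leq \eta$ for all $z \in \B(x,R)$.
	\end{enumerate}
	Then every Lipschitz function $\varphi : D \to \R$ satisfies
	\[
	\Bigl|\int\varphi\,d\nu - \int_\Sigma\varphi\,d\xi\Bigr| \leq c\bigl(e^{cR}\eta + e^{-R/c}\bigr)\bigl(\sup|\varphi| + \Lip(\varphi)\bigr) \ .
	\]
\end{lem}

\begin{proof}
For unit vectors $\xi_i$ and $\zeta_i$ with angle $\alpha$, let $P_i(r\zeta_i,\xi_i)$ be the Poisson kernel of $X_i$ at the point $\exp(r\zeta_i)$. Its integral in $\xi_i$ is $1$. Its integral in $\zeta_i$ does not depend on $\xi_i$, because the isotropy group is transitive on the unit sphere, and thus is $1$ too. Comparison with the hyperbolic plane gives $P_i \leq (\cosh r - \sinh r\cos\alpha)^{-h_i}$. Since $h_i \geq 2$,
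\begin{equation}
	\label{eq:concentration}
	P_i(r\zeta_i,\xi_i) \leq ce^{-r} \quad\text{whenever } \alpha \geq e^{-r/4} \ .
\end{equation}
Applying the Cauchy-Schwarz inequality on the cap $\{\alpha < e^{-r/4}\}$, we get $\int P_i^{1/2}\,d\xi_i \leq ce^{-r/c}$. As $\Xi(x,z)$ is the product of these integrals, the first statement follows.

Push $\nu$ to a measure $\hat\nu$ on $\Sigma$ by a Borel nearest point map. By (1), this changes the integral of a Lipschitz function by at most $c\eta$ times its Lipschitz constant. In view of \eqref{eq:blip}, $\hat\nu$ satisfies (2) with $ce^{cR}\eta$ in place of $\eta$. Choose $r = R/c$ such that the points $z(\zeta) \defl (\exp(r\zeta_i))_i$, $\zeta \in \Sigma$, lie in $\B(x,R)$, and consider
\[
\int_\Sigma\int_\Sigma \varphi(\zeta)\,e^{-2b_{z(\zeta)}(\xi)}\,d\hat\nu(\xi)\,d\zeta \ .
\]
If we integrate first in $\xi$, we see that this differs from $\int_\Sigma\varphi\,d\zeta$ by at most $ce^{cR}\eta\sup|\varphi|$. If we integrate first in $\zeta$ and use \eqref{eq:concentration}, we see that it differs from $\int\varphi\,d\hat\nu$ by at most $ce^{-r/4}\Lip(\varphi)$.
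\end{proof}

The map $z \mapsto e^{-b_z}$ sends $X$ injectively into the unit sphere of $L^2(\Sigma)$, and $\arccos\Xi$ is the pullback of the angular distance. A unit vector uniformly distributed in $\R^{m_i}$ has mean zero and covariance $I/m_i$. So the round metric pulls back to $g$. By homogeneity and the decay of $\Xi$, it follows that $d_\Xi$ is a distance on $M$. It is at most the Riemannian distance of $g$, is bi-Lipschitz equivalent to it, and induces it as its length distance.

\subsection{The barycenter map}

We use the barycenter map of \cite{BCG2} for measures on an orbit, as in \cite{Sa,S2}, with the smooth functions $w_p$ in place of distance functions. Write $w_\gamma \defl w_{\gamma o}$. For $x \in X$ we regard $w(x)$ as the function $\gamma \mapsto w_\gamma(x)$ on $\Gamma$. Products and exponentials of functions on $\Gamma$ are taken pointwise. Note that $|w(x) - w(y)| \leq \sqrt m\,d(x,y)$ uniformly on $\Gamma$.

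Any $f \in S^\infty$ defines the probability measure $\nu_f \defl \sum_\gamma f(\gamma)^2\delta_{\gamma o}$ on $X$. The function
\[
x \mapsto \sum_\gamma f(\gamma)^2\bigl(w_\gamma(x) - w_\gamma(o)\bigr)
\]
is smooth with positive definite Hessian. By dominated convergence it tends to infinity along every ray from $o$. So it has a unique minimum point $\beta(f)$. The map $\beta : S^\infty \to X$ is equivariant, and it is smooth by the implicit function theorem. In particular $S^\infty \to Q$ is a locally isometric covering. The induced map $Q \to M$ is also denoted by $\beta$.

Let $H_f$ and $K_f$ be the endomorphisms \eqref{eq:hk} for $\nu_f$ at $\beta(f)$, and define
\[
L_f : T_{\beta(f)}X \to T_fS^\infty \ , \qquad L_f e \defl -f\,dw(e) \ .
\]
Then $L_f^*L_f = H_f$. Differentiating the identity $\sum_\gamma f(\gamma)^2\nabla w_\gamma(\beta(f)) = 0$, we obtain
\begin{equation}
	\label{eq:dbeta}
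	D\beta_f = K_f^{-1}L_f^* \ .
\end{equation}

\begin{lem}
	\label{lem:bary}
	Let $J$ be the Jacobian of $\beta$ on an $m$-plane $\tau \subset T_fS^\infty$.
	\begin{enumerate}
		\item $J \leq 1$.
		\item If $J \geq 1 - \eta$ and $\eta$ is small, then $|H_f - I| + |K_f - I| \leq c\eta^{1/4}$ and
		\[
		|v - L_fD\beta_f v| \leq c\eta^{1/4}|v| \quad\text{for all } v \in \tau \ .
		\]
		\item There is $r_0 > 0$ such that $|D\beta| \leq 2\sqrt m$ on the $r_0$-neighborhood of the set $\cK \defl \{f \in S^\infty : |K_f - I| \leq \frac14\}$.
	\end{enumerate}
\end{lem}

\begin{proof}
If $H_f$ is singular, then $J = 0$. Otherwise $O \defl L_fH_f^{-1/2}$ is an isometric embedding, and by \eqref{eq:dbeta},
\[
J = \frac{\sqrt{\det H_f}}{\det K_f}\cdot\bigl|\det(O^*|_\tau)\bigr| \ .
\]
Both factors are at most $1$, which proves (1). In the situation of (2) both are at least $1-\eta$, so Lemma~\ref{lem:det} gives the bound on $H_f$ and $K_f$. All singular values of $O^*|_\tau$ lie in $[1-\eta,1]$, and hence $|v - OO^*v| \leq \sqrt{2\eta}\,|v|$ on $\tau$. Since $L_fD\beta_f = OH_f^{1/2}K_f^{-1}H_f^{1/2}O^*$, statement (2) follows.

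For (3), follow a unit speed geodesic of $S^\infty$ that starts in $\cK$. As long as $|K_f - I| \leq \frac12$, we have $|D\beta_f| \leq 2\sqrt m$ by \eqref{eq:dbeta}. During this time the covariant derivative of $K_f$ along the image curve is at most $c$, because the second and third derivatives of the $w_\gamma$ are uniformly bounded. So this time is at least $1/(4c)$.
\end{proof}

Similar local Lipschitz bounds appear in \cite{BCG2} and \cite{S2}.

\begin{lem}
	\label{lem:volume}
	The spherical volume of $M$ is $V$.
\end{lem}

\begin{proof}
If $C \in \cC(M)$, then $\beta_\# C = \curr M$, and so $\bM(C) \geq V$ by Lemma~\ref{lem:bary}(1). Conversely, let $s > 1$. The function $p \mapsto e^{-2sw_p(x)}$ is integrable on $X$, because balls in $X_i$ grow like $e^{h_ir}$. As $\Gamma$ is cocompact, $e^{-sw(x)}$ belongs to $\ell^2(\Gamma)$. Its normalization defines a smooth equivariant map $X \to S^\infty$, whose differential has squared Hilbert-Schmidt norm at most $s^2m$. Its Jacobian is thus at most $s^m$. The induced map $M \to Q$ pushes $\curr M$ to an element of $\cC(M)$ of mass at most $s^mV$.
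\end{proof}

\section{Proof of the main theorem}

In this section $C \in \cC(M)$ satisfies $\bM(C) \leq V + \delta$. Since the flat distance in Theorem~\ref{thm:main} is at most $2V + 1$, we may assume that $\delta$ is smaller than a constant depending on $M$. We write $\epsilon$ for any positive quantity that is bounded by $c\delta^\kappa$. Given $R \geq 1$, we write $\epsilon_R$ for any positive quantity that is bounded by $ce^{cR}\delta^\kappa$, with $c$ and $\kappa$ independent of $R$. The preimage in $S^\infty$ of a set $A \subset Q$ is denoted by $\tilde A$.

The first proposition plays the role that \cite[Proposition~3.1]{Z} has in Lipschitz-volume rigidity. It says that most of the lifted cycle lies close to one leaf $y \mapsto fe^{w(\beta(f)) - w(y)}$.

\begin{prop}
	\label{prop:leaf}
	Suppose $R \geq \max(2,\diam M)$. There is a Borel set $A \subset \spt(C)$, with $\beta(A)$ Borel, such that:
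	\begin{enumerate}
		\item $\|C\|(Q\setminus A) \leq \epsilon_R$ and $\Vol(M\setminus\beta(A)) \leq \epsilon_R$,
		\item $|H_f - I| + |K_f - I| \leq \epsilon$ for all $f \in \tilde A$,
		\item if $f,f' \in \tilde A$ and $d(\beta(f),\beta(f')) \leq R$, then
		\[
		\bigl\|f' - fe^{w(\beta(f)) - w(\beta(f'))}\bigr\| \leq \epsilon_R \ .
		\]
	\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ and $\theta$ represent $C$, and let $J$ be the Jacobian of $\beta$ along $S$. Let $N(y)$ be the sum of $\theta$ over $S \cap \beta^{-1}(y)$. Because $\beta_\# C = \curr M$, the coefficients of almost every slice $\langle C,\beta,y\rangle$ add up to $1$. Thus $N \geq 1$ almost everywhere, and by \eqref{eq:area} and Lemma~\ref{lem:bary}(1),
\[
V \leq \int_M N\,d\cH^m = \int J\,d\|C\| \leq \bM(C) \leq V + \delta \ .
\]
Let $G \subset S$ be the set where the tangent plane exists and $J \geq 1 - \sqrt\delta$. Since $N$ is integer valued, we obtain the following consequences:
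\begin{itemize}
	\item $\|C\|(Q\setminus G) \leq \sqrt\delta$.
	\item For all $y \in M$ outside a set of volume at most $\delta + \sqrt\delta$, the set $S \cap \beta^{-1}(y)$ consists of a single point $f_y$, this point lies in $G$, and $\langle C,\beta,y\rangle = \curr{f_y}$.
\end{itemize}
By Lemma~\ref{lem:bary}(2), the bound in (2) holds on $\tilde G$. In particular $\tilde G \subset \cK$.

Let $\tilde C$ be the lift of $C$ to $S^\infty$. It is a $\Gamma$-invariant, locally integral cycle. As $\spt(C)$ is compact, $\beta$ is proper on $\spt(\tilde C)$. We identify $X$ with $\R^m$ by the exponential map at $o$ and write $\pi : S^\infty \to \R^m$ for $\beta$ in these coordinates. The identification preserves balls around $o$, the map from $X$ to $\R^m$ is $1$-Lipschitz, and its inverse is $ce^{cR}$-Lipschitz on $\oB(0,12R)$. A point of $M$ has at most $ce^{cR}$ lifts in this ball.

Define the smooth map
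\[
\Psi : S^\infty \to \ell^2(\Gamma) \ , \qquad \Psi(f) \defl fe^{w(\beta(f)) - w(o)} \ .
\]
Its differential is
\begin{equation}
	\label{eq:dpsi}
	D\Psi_f v = \bigl(v - L_fD\beta_f v\bigr)\,e^{w(\beta(f)) - w(o)} \ .
\end{equation}
Set $\chi \defl \max(0, 1 - \dist(\cdot,\cK)/r_0)$. For a unit vector $a \in \ell^2(\Gamma)$ let
\[
\varphi_a \defl \chi\,\langle\Psi,a\rangle \ , \qquad u_a(y) \defl \langle\tilde C,\pi,y\rangle(\varphi_a) \ .
\]
On $\Omega \defl \pi^{-1}(\oB(0,12R))$ the exponential factor in \eqref{eq:dpsi} is at most $e^{cR}$. By parts (2) and (3) of Lemma~\ref{lem:bary}, the following holds $\|\tilde C\|$-almost everywhere in $\Omega$:
\begin{itemize}
	\item $d^S\varphi_a = 0$ where $\chi = 0$,
	\item $|d^S\pi| \leq c$ and $|d^S\varphi_a| \leq ce^{cR}$ where $\chi > 0$,
	\item $|d^S\varphi_a| \leq \epsilon_R$ on $\tilde G$, since $\chi = 1$ there.
\end{itemize}
By Lemma~\ref{lem:bv}, it holds $|Du_a| \leq \mu$ on $\oB(0,12R)$, where
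\[
\mu \defl \epsilon_R\,\pi_\#\bigl(\|\tilde C\|\res(\Omega\cap\tilde G)\bigr) + ce^{cR}\,\pi_\#\bigl(\|\tilde C\|\res(\Omega\setminus\tilde G)\bigr) \ .
\]
This measure does not depend on $a$. The measure $\|\tilde C\|\res\Omega$ projects to at most $ce^{cR}\|C\|$, and so $\mu(\R^m) \leq \epsilon_R$.

Fix a countable dense set of unit vectors $a$. Let $E$ be the set of points $y \in \B(o,2R)$ such that:
\begin{itemize}
	\item $\tilde S \cap \beta^{-1}(y)$ consists of a single point $f_y$, which lies in $\tilde G$,
	\item $y$ is a Lebesgue point of $u_a$ with value $\langle\Psi(f_y),a\rangle$ for each of these $a$,
	\item $M_\mu(y) \leq \mu(\R^m)^{1/2}$.
\end{itemize}
The description of the slices and the weak type estimate for $M_\mu$ show that $\B(o,2R)\setminus E$ has volume at most $\epsilon_R$. After removing a null set, $E$ is Borel. We apply \eqref{eq:maximal} to $u_a$ and take the supremum over $a$. This gives
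\begin{equation}
	\label{eq:psiconstant}
	\|\Psi(f_y) - \Psi(f_{y'})\| \leq cR\,\mu(\R^m)^{1/2} \leq \epsilon_R \quad\text{for all } y,y' \in E \ .
\end{equation}

Let $Y \subset M$ consist of the points all of whose lifts in $\B(o,2R)$ belong to $E$, and set $A \defl S \cap \beta^{-1}(Y)$. Then $A \subset G$, $\beta(A) = Y$ and $\Vol(M\setminus Y) \leq \epsilon_R$. By \eqref{eq:area} it holds $\|C\|(A) \geq \Vol(Y)$, and thus $\|C\|(Q\setminus A) \leq \delta + \epsilon_R$. This proves (1) and (2).

Statement (3) is invariant under $\Gamma$, so we may assume that $y \defl \beta(f)$ lies in $\B(o,R)$. Then $y$ and $y' \defl \beta(f')$ belong to $E$, with $f = f_y$ and $f' = f_{y'}$. Multiplying the vector in \eqref{eq:psiconstant} by $e^{w(o) - w(y')} \leq e^{cR}$ yields (3).
\end{proof}

Next we compute the inner products. There is no restriction on the distance of the barycenters here. This is essential, because $d_Q$ involves all of $\Gamma$.

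\begin{prop}
	\label{prop:kernel}
	There is a Borel set $A \subset \spt(C)$ with $\tilde A \subset \cK$ and $\|C\|(Q\setminus A) \leq \epsilon$ such that
	\[
	\bigl|\langle f,f'\rangle - \Xi(\beta(f),\beta(f'))\bigr| \leq \epsilon \quad\text{for all } f,f' \in \tilde A \ .
	\]
\end{prop}

\begin{proof}
Let $A$ be the set of Proposition~\ref{prop:leaf} for $R \defl \kappa_0\log(1/\delta)$. The constant $\kappa_0 > 0$ is chosen so small that each of the finitely many bounds $ce^{cR}\delta^\kappa$ which occur in that proposition and below is still a constant times a positive power of $\delta$.

Fix $f \in \tilde A$ and set $x \defl \beta(f)$. We regard $\nu_f$ as a measure on the set $D$ of Subsection~\ref{sec:poisson}, formed at $x$. The trace of the $i$th diagonal block of $H_f$ is $m_i\int|\xi_i|^2\,d\nu_f$. So Proposition~\ref{prop:leaf}(2) gives
\[
\int(1 - |\xi_i|)\,d\nu_f \leq \epsilon \ .
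\]
For every $z \in X$ it holds
\[
\int e^{-2b_z}\,d\nu_f = \bigl\|fe^{w(x) - w(z)}\bigr\|^2 \ .
\]
If $z = \beta(f') \in \B(x,R)$ for some $f' \in \tilde A$, then this differs from $\|f'\|^2 = 1$ by at most $\epsilon_R$, by Proposition~\ref{prop:leaf}(3). Small balls of radius $r$ in $M$ have volume at least $r^m/c$, so Proposition~\ref{prop:leaf}(1) implies that $\beta(\tilde A)$ is $\epsilon_R$-dense in $X$. With \eqref{eq:blip} it follows that
\[
\Bigl|\int e^{-2b_z}\,d\nu_f - 1\Bigr| \leq \epsilon_R \quad\text{for all } z \in \B(x,R-1) \ .
\]
We can now apply Lemma~\ref{lem:poisson}. By the choice of $R$,
\[
\Bigl|\int\varphi\,d\nu_f - \int_\Sigma\varphi\,d\xi\Bigr| \leq \epsilon\,\bigl(\sup|\varphi| + \Lip(\varphi)\bigr)
\]
for all Lipschitz functions $\varphi$ on $D$. For $\varphi = e^{-b_z}$ the bracket on the right is at most $ce^{c\,d(x,z)}$. Hence there is a constant $0 < \kappa_1 \leq \kappa_0$ such that, with $R_1 \defl \kappa_1\log(1/\delta)$,
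\begin{equation}
	\label{eq:near}
	\Bigl|\sum_\gamma f(\gamma)^2e^{w_\gamma(x) - w_\gamma(z)} - \Xi(x,z)\Bigr| \leq \epsilon \quad\text{for all } z \in \B(x,R_1) \ .
\end{equation}
All constants are independent of $f \in \tilde A$.

Let $f' \in \tilde A$ and $x' \defl \beta(f')$. If $d(x,x') \leq R_1$, then Proposition~\ref{prop:leaf}(3) shows that $\langle f,f'\rangle$ differs by at most $\epsilon$ from the sum in \eqref{eq:near} with $z = x'$. This proves the claim in this case.

Suppose $d(x,x') > R_1$. Let $z$ and $z'$ be the points of the geodesic segment from $x$ to $x'$ with $d(x,z) = d(x',z') = R_1$. Each $w_\gamma$ is convex on this segment, and therefore
\[
\bigl(w_\gamma(x) - w_\gamma(z)\bigr) + \bigl(w_\gamma(x') - w_\gamma(z')\bigr) \geq 0 \ .
\]
By the Cauchy-Schwarz inequality and \eqref{eq:near}, applied to $f$ and to $f'$,
\begin{align*}
|\langle f,f'\rangle| & \leq \sum_\gamma |f(\gamma)|\,e^{(w_\gamma(x) - w_\gamma(z))/2}\,|f'(\gamma)|\,e^{(w_\gamma(x') - w_\gamma(z'))/2} \\
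 & \leq \bigl(\Xi(x,z) + \epsilon\bigr)^{1/2}\bigl(\Xi(x',z') + \epsilon\bigr)^{1/2} \ .
\end{align*}
By Lemma~\ref{lem:poisson}, the numbers $\Xi(x,z)$, $\Xi(x',z')$ and $\Xi(x,x')$ are at most $ce^{-R_1/c} \leq \epsilon$. So the claim holds in this case too.
\end{proof}

It remains to pass from distances to currents.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The spherical volume was computed in Lemma~\ref{lem:volume}. Let $A$ be the set of Proposition~\ref{prop:kernel}. For $f,f' \in S^\infty$,
\[
\cos d_Q(\Gamma f,\Gamma f') = \sup_\gamma\,\langle f,\gamma f'\rangle \ , \qquad \cos d_\Xi(\Gamma\beta(f),\Gamma\beta(f')) = \sup_\gamma\,\Xi(\beta(f),\beta(\gamma f')) \ .
\]
The set $\tilde A$ is $\Gamma$-invariant and $\arccos$ is $\frac12$-H\"older. So there is $\eta = c\delta^\kappa$ such that $\|C\|(Q\setminus A) \leq \eta$ and
\begin{equation}
	\label{eq:distortion}
	\bigl|d_Q(p,p') - d_\Xi(\beta(p),\beta(p'))\bigr| \leq \eta \quad\text{for all } p,p' \in A \ .
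\end{equation}
As $\delta$ is small, we may assume that $\eta < r_0/4$.

We slice $C$ with the function $\dist(\cdot,A)$. The masses of the slices at the levels in $(0,\eta)$ have integral at most $\|C\|(Q\setminus A) \leq \eta$. Hence there is $0 < s < \eta$ such that, for $U \defl \{\dist(\cdot,A) \leq s\}$, the current $C' \defl C\res U$ is integral with
\[
\bM(\partial C') \leq 2 \ , \qquad \bM(C - C') \leq \eta \ .
\]
Two points of $U$ at distance less than $r_0/2$ are joined by almost shortest curves whose lifts stay in the $r_0$-neighborhood of $\cK$. Since $(M,d_\Xi)$ is bounded, Lemma~\ref{lem:bary}(3) shows that $\beta : U \to (M,d_\Xi)$ is $c$-Lipschitz. It follows that \eqref{eq:distortion} holds on $U$ with $\eta' \defl c\eta$ in place of $\eta$.

Extend $d_Q$ and $d_\Xi$ to the disjoint union of $Q$ and $M$ by letting the distance from $p \in Q$ to $y \in M$ be
\[
\inf_{p' \in U}\bigl(d_Q(p,p') + \eta' + d_\Xi(\beta(p'),y)\bigr) \ .
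\]
The triangle inequality follows from the distortion bound on $U$. Embed this metric space isometrically into a Banach space. There the inclusion of $U$ and the map $\beta|_U$ are $c$-Lipschitz and differ by at most $\eta'$. By \eqref{eq:homotopy},
\[
\beta_\# C' - C' = W' + \partial W \ , \qquad \bM(W') + \bM(W) \leq c\eta \ .
\]
Moreover $\curr M - \beta_\# C' = \beta_\#(C - C')$. By Lemma~\ref{lem:bary}(1) this current has mass at most $\eta$ with respect to $g$, and hence also with respect to $d_\Xi$. Thus
\[
\curr M - C = \bigl(\beta_\#(C - C') - (C - C') + W'\bigr) + \partial W
\]
shows that $d_{\cF}(C,(M,d_\Xi,\curr M)) \leq c\eta$, as claimed.

Consequently every minimizing sequence converges to $(M,d_\Xi,\curr M)$. Any other limit has intrinsic flat distance zero from this space and is therefore isomorphic to it.
\end{proof}

\section{Counterexamples and comments}
\label{sec:comments}

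By Proposition~\ref{prop:kernel}, a subset of almost full mass of an almost minimizing cycle has almost the distances of $(M,d_\Xi)$. The next example shows that one has to pass to a subset.

\begin{ex}
	\label{ex:gh}
For $j \geq 1$ let $f_j \in S^\infty$ be the normalized characteristic function of a subset of $\Gamma$ with $4^j$ elements. Then $\langle f_j,\gamma f_l\rangle \leq 2^{-|j-l|}$ for all $\gamma$, so the images of the $f_j$ in $Q$ are $\pi/3$-separated. Let $(C_l)$ be a minimizing sequence. Add to $C_l$ the boundaries of $l$ small $(m+1)$-balls around the images of $f_1,\dots,f_l$. Choose the radii such that these spheres are $\|C_l\|$-null and have total mass at most $1/l$. The new sequence is still minimizing in $\cC(M)$. For large $l$ the support of its $l$th member contains $l$ points that are $\pi/4$-separated. So no subsequence of the supports converges to a compact space in the Gromov-Hausdorff sense.
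\end{ex}

The theorem fails for closed surfaces of genus at least two. There every hyperbolic structure gives rise to a spherical Plateau solution, see \cite{S1} and \cite{CLS}. In our proof the obstruction is Lemma~\ref{lem:det}. For $X$ the hyperbolic plane and in the limiting case $\tr H = 2$, formula \eqref{eq:blocks} gives $\det K = \det H$. So $\sqrt{\det H}/\det K$ is minimal at $H = I$ instead of maximal.

Proposition~\ref{prop:kernel} can also be read as a statement about representations. Taking $f' = \gamma f$ and $x = \beta(f)$, we get
\[
\sup_{\gamma \in \Gamma}\bigl|\langle f,\gamma f\rangle - \Xi(x,\gamma x)\bigr| \leq c\delta^\kappa \quad\text{for all } f \in \tilde A \ .
\]
The function $\gamma \mapsto \Xi(x,\gamma x)$ is a matrix coefficient of the representation of $\Gamma$ on the square integrable half-densities of the Furstenberg boundary. So along a minimizing sequence, the matrix coefficients of most points approach those of this boundary representation, uniformly on the whole group.

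We do not know the best exponent $\kappa$, and the one produced by the proof is small. Two further cases are not covered here. One is that of closed $3$-manifolds with a nontrivial geometric decomposition, for which \cite{S1} determines the length distance of the solutions. The other is that of symmetric spaces with an irreducible factor of higher rank, where our argument would need a substitute for Lemma~\ref{lem:det}.

\end{document}
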